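# Delocalized Domain Walls in Exclusion Processes with Equal Bottlenecks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the totally asymmetric simple exclusion process on a ring of $N$ sites with $k\ge2$ identical bottlenecks, which are either slow bonds or smooth minima of the jump rate. We prove that the jams behind the bottlenecks exchange mass according to a reflected Brownian motion in a polytope. The domain walls are therefore delocalized in the steady state, as predicted by Sarkar and Basu and by Banerjee and Basu. The time scale is of order $N^2$ for slow bonds and $N^{7/3+o(1)}$ for quadratic minima. The proofs use last passage percolation and comparison with the current through an isolated bottleneck.

## 1 Introduction

In the totally asymmetric simple exclusion process (TASEP) on a ring, each particle attempts to jump one step to the right, and succeeds if the target is empty. The rate of an attempt may depend on the bond, and a place where it is small is a bottleneck. At intermediate densities a macroscopic jam forms behind a bottleneck. The rear end of the jam is called a domain wall. We ask where the walls are, and how they move, when several bottlenecks are equally strong.

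One bottleneck is well understood. Janowsky and Lebowitz [JL] introduced the ring with a slow bond, where conservation of mass fixes the macroscopic position of the wall. Hydrodynamic limits with a blockage were proved by Seppäläinen [Se] and Bahadoran [Ba]. Basu, Sidoravicius and Sly [BSS] showed that every slow bond lowers the maximal current. Its invariant measures and the Gaussian fluctuations of its current are treated by Basu, Sarkar and Sly [BSaS].

With equal bottlenecks, conservation of mass fixes only the total size of the jams. Every division of this total is stationary for the hydrodynamic equation, so these results do not determine even the macroscopic steady state. From mean field theory and simulations, Sarkar and Basu [SB] predicted that two equal slow bonds produce two walls which wander over macroscopic distances. Banerjee and Basu [BB] predicted the same for a smooth rate with two identical minima. For two slow bonds, Szavits-Nossan [SN] computed the first terms of the expansion in the slow rate. We know of no proof of delocalization at fixed rates in either case.

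A related picture is the domain wall theory of the open TASEP on its coexistence line [KSKS], where Elboim and Schmid [ES] proved that the mixing time has order $N^2$. That model has an explicit invariant measure. None is known for ours.

In this article we prove both predictions, for any number of bottlenecks and slow bonds of any strength. We identify the motion of the walls (Theorem 2.1) and deduce the steady state (Theorem 2.2). The limit is a closed Brownian queueing network, as in [HWC], with finite buffers. It has the same form for both kinds of bottleneck, but the time scales differ (Theorem 2.3).

## 2 Notation and Results

We first define the process and its limit. We then state the results and outline the proofs.

Fix $k\ge2$ and rationals $0=y_0<\dots<y_k=1$, and extend them by $y_{i+k}=y_i+1$. The size $N$ runs through the integers for which all $x_i=Ny_i$ are integers. Fix $r\in(0,1]$ and a positive, continuous, 1-periodic function $\lambda$. The bond $(x,x+1)$ has rate $r_x=r$ if $x$ is one of the $x_i$, and rate $r_x=\lambda(x/N)$ otherwise. The generator on $\{0,1\}^{\mathbb Z/N\mathbb Z}$ is
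$$\mathcal Lf(\eta)=\sum_x r_x\,\eta(x)(1-\eta(x+1))\big(f(\eta^{x,x+1})-f(\eta)\big),$$
where $\eta^{x,x+1}$ is $\eta$ with the two values exchanged. There are $K$ particles, and $K/N\to\rho$.

The height function $h_t:\mathbb Z\to\mathbb Z$ satisfies $h_0(0)=0$ and $h_t(x-1)-h_t(x)=\eta_t(x)$. The value $h_t(x)$ increases by one at each jump across $(x,x+1)$. Thus $h_t(x+N)=h_t(x)-K$.

Let $J$ be the maximal current of the TASEP on $\mathbb Z$ with one bond of rate $r$ and all others of rate one; see (3.2). Then $J=1/4$ for $r=1$, and $J<1/4$ for $r<1$ by [BSS]. We assume the following.

**A1** (Identical Bottlenecks) We have $\lambda(0)=1$. There is $0<\delta<\frac14\min_i(y_i-y_{i-1})$ such that $\lambda(y_i+z)=\lambda(z)$ for all $i$ and $|z|\le\delta$.

**A2** (No Other Bottleneck) We have $\lambda(y)>4J$ for $y\notin\{y_i\}$.

Let $\rho_-(y)\le\rho_+(y)$ be the roots $u$ of $\lambda(y)u(1-u)=J$, and put $D=\rho_+-\rho_-$.

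**A3** (Coexistence) We have $\int_0^1\rho_-<\rho<\int_0^1\rho_+$.

Assumptions A1 and A2 cover slow bonds ($\lambda\equiv1$, any $r<1$) and identical strict global minima of $\lambda$ ($r=1$).

The segment $(y_{i-1},y_i)$ can hold an excess mass $b_i=\int_{y_{i-1}}^{y_i}D$. The total excess is $q=\rho-\int_0^1\rho_-$. Put
$$\mathcal P=\Big\{Q\in\prod_{i=1}^k[0,b_i]:\ \sum_iQ_i=q\Big\}.$$
For $Q\in\mathcal P$, define the wall $z_i\in[y_{i-1},y_i]$ by $\int_{z_i}^{y_i}D=Q_i$. The profile $\rho_Q$ equals $\rho_-$ on each $(y_{i-1},z_i)$ and $\rho_+$ on each $(z_i,y_i)$.

Let $B_1,\dots,B_k$ be independent standard Brownian motions, with indices read modulo $k$. Put
$$\Phi(y,z)=\max\Big\{-\int_y^z\rho_-,\ -\int_y^z\rho_+\Big\}.$$
For a continuous $g$ with $g(y+1)=g(y)-\rho$, define
$$\mathcal H(t,z)=\inf\Big\{g(y)+\Phi(y,y_{i_1})+\sum_{j=1}^{l-1}\Phi(y_{i_j},y_{i_{j+1}})+\Phi(y_{i_l},z)+\sum_{j=1}^l\big(B_{i_j}(t_j)-B_{i_j}(t_{j-1})\big)\Big\}.\tag{2.1}$$
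The infimum is over all *chains*, that is, over $l\ge1$, $y\in\mathbb R$, $i_1,\dots,i_l\in\mathbb Z$ and $0=t_0\le\dots\le t_l=t$. Set
$$H_i(t)=\mathcal H(t,y_i),\qquad Q_i(t)=H_{i-1}(t)-H_i(t)-\int_{y_{i-1}}^{y_i}\rho_-.$$

**Theorem 2.1** (Brownian Motion of the Walls). *Assume A1–A3. There are numbers $T_N\ge cN^2$ and $J_N\to J$ with the following property. If $h_0(\lfloor Nz\rfloor)/N\to g(z)$ uniformly on $[0,1]$, then*
$$\frac{h_{tT_N}(\lfloor Nz\rfloor)-J_NT_Nt}{N}\ \Longrightarrow\ \mathcal H(t,z)$$
*in law, locally uniformly on $(0,\infty)\times\mathbb R$. The density $-\partial_z\mathcal H(t,\cdot)$ equals $\rho_{Q(t)}$. The process $Q$ is a continuous Markov process in $\mathcal P$, and*
$$dQ_i=dB_{i-1}-dB_i-dL_{i-1}+dL_i.\tag{2.2}$$
*Here $L_i$ is continuous, nondecreasing, starts at zero, and increases only when $Q_i=0$ or $Q_{i+1}=b_{i+1}$.*

So a bottleneck loses current only when the jam behind it is exhausted or the next jam reaches it. The second result is the predicted delocalization.

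**Theorem 2.2** (Delocalization in the Steady State). *Assume A1–A3. The process $Q$ has a unique invariant law $\pi$. Under the invariant measure of the exclusion process, $h_0(\lfloor Nz\rfloor)/N$ converges in law, uniformly on $[0,1]$, to $-\int_0^z\rho_Q$ with $Q\sim\pi$. For $k=2$, the variable $Q_1$ is uniform on*
$$I=[\max(0,q-b_2),\ \min(q,b_1)].$$

For $k=2$, the density of each wall is thus proportional to $D$ on its range. For two slow bonds it is uniform, and the mean profile is piecewise linear. The last result identifies $T_N$.

**Theorem 2.3** (Two Time Scales). *Assume A1–A3.*

*a. Let $r<1$ and $\lambda=1$ on $[-\delta,\delta]$. There is $\sigma=\sigma(r)>0$ such that $T_N\sim N^2/\sigma^2$. The stationary current of the ring is*
$$J-\frac{\sigma^2\beta}{N}+o(1/N),\qquad \beta=\mathbb E_\pi L_0(1).$$
*For $k=2$ we have $\beta=1/|I|$.*

*b. Let $r=1$ and $cz^2\le\lambda(z)-1\le Cz^2$ on $[-\delta,\delta]$. For every $\varepsilon>0$ and all large $N$,*
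$$N^{7/3-\varepsilon}\le T_N\le C'N^{7/3}.$$

**Remark 1.**

1. A quadratic minimum has effective width $N^{2/3}$. Its integrated current fluctuates by $N^{1/3}$ in a period of length $N$, and $N^{4/3}$ periods are needed to move a mass $N$. This explains the exponent $7/3$.
2. Assumption A1 asks for more than equal minimal values. We do not treat minima of different shapes.
3. Our use of independent slabs in Sections 4 and 6 follows the work of Chatterjee and Dey [CD] and of Dey, Joseph and Peled [DJP] on passage times in thin strips.

In Section 3 we express the jump times through maximal paths and estimate paths away from the bottlenecks. In Section 4 we prove an invariance principle for an isolated bottleneck, on a scale defined by its own variance. In Section 5 we show that a maximal path changes bottleneck a bounded number of times, which gives Theorems 2.1 and 2.2. We estimate the variance in Section 6. The properties of (2.1) are proved in Appendix A.

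## 3 Last Passage Times and Costs of Paths

This section contains the representation of the process and the estimates used in the rest of the paper.

A vertex $(x,n)\in\mathbb Z^2$ has *position* $x$ and *level* $2n+x$. A path takes steps $(1,0)$ and $(-1,1)$, each of which raises the level by one. Let $\omega(x,n)$ be exponential variables of mean one. They are invariant under the shift $(N,-K)$ and otherwise independent. Put $w(x,n)=\omega(x,n)/r_x$.

For a path $\gamma$, let $|\gamma|$ be its number of steps. Let $W(\gamma)$ be the sum of $w$ over its vertices other than the first. Since $0<K<N$, a path never meets two shifted copies of one vertex.

Let $G(x,n)=\inf\{t:h_t(x)\ge n\}$. The height at $x$ can reach $n$ once $h(x-1)\ge n$ and $h(x+1)\ge n-1$. Hence we can realize the process by
$$G(x,n)=\max\{G(x-1,n),G(x+1,n-1)\}+w(x,n),\qquad n>h_0(x),$$
with $G=0$ elsewhere. By iteration,
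$$G(v)=\max\{w(v_0)+W(\gamma)\},\tag{3.1}$$
where $\gamma$ runs from a vertex $v_0=(x,h_0(x)+1)$ to $v$.

We also use the plane, with fully independent $\omega$. Let $S_\infty(m,n)$ be the maximal weight from $(0,m)$ to $(0,n)$ when the rate is $r$ at position $0$ and one elsewhere. By superadditivity,
$$1/J=\lim_n\mathbb ES_\infty(0,n)/n=\sup_n\mathbb ES_\infty(0,n)/n.\tag{3.2}$$
Let $\Gamma(a,b)$ be the maximal $\omega$-weight of a path from the origin with $a$ steps $(1,0)$ and $b$ steps $(-1,1)$. Put $\psi(a,b)=(\sqrt a+\sqrt b)^2$. The shape theorem [Ro, Ma] and the concentration given by the Poincaré inequality for exponential variables [BL] yield, uniformly in $a,b$,
$$\mathbb P\big(|\Gamma(a,b)-\psi(a,b)|>\varepsilon(a+b)\big)\le C_\varepsilon e^{-c_\varepsilon\sqrt{a+b}}.\tag{3.3}$$

By A3 there is $\alpha_N$, bounded away from $0$ and $1$, such that $\theta_N=\rho_-+\alpha_ND$ has integral $K/N$ over a period. The function
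$$p(x,n)=n+N\int_0^{x/N}\theta_N$$
is invariant under the shift $(N,-K)$. Each step increases it by an amount in $[\min\rho_-,1]$, and $|p(x,h_0(x))|\le N$.

We consider only vertices with $|p|\le N^5$. Up to shifts there are polynomially many. An event is *overwhelming* if its complement has probability $O(N^{-m})$ for every $m$. For a path from $(x,n)$ to $(x',n')$, put
$$\operatorname{cost}(\gamma)=n'-n-JW(\gamma).$$

**Lemma 3.1.** *There are $C,c_0>0$ such that, for each $\varepsilon>0$, the following event is overwhelming.*

*a. Every path has $W(\gamma)\le C(|\gamma|+\log^2N)$.*

*b. Every path from position $x$ to position $x'$ which avoids the positions $x_i$ satisfies*
$$\operatorname{cost}(\gamma)\ge N\Phi(x/N,x'/N)-\varepsilon(|\gamma|+N),\tag{3.4}$$
$$\operatorname{cost}(\gamma)+N\int_{x/N}^{x'/N}\theta_N\ge c_0\sum_{(u,m)\in\gamma}D(u/N)^2-\varepsilon(|\gamma|+N).\tag{3.5}$$

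*c. For $m\le n$, some path from $(x_i,m)$ to $(x_i,n)$ stays within $\varepsilon N$ of $x_i$ and costs at most $\varepsilon(n-m+N)$.*

*d. For $|x-x'|\le N/\varepsilon$, some path from position $x$ to position $x'$ has at most $C_\varepsilon N$ steps and costs at most $N\Phi(x/N,x'/N)+\varepsilon N$. Either its first or its last vertex may be prescribed.*

*Proof.* Part a follows from a Chernoff bound, since $2^j$ paths of $j$ steps leave each vertex.

For b, cut $\gamma$ into pieces of $M=\lfloor\sqrt N\rfloor$ steps. The remainder contributes $O(M)$ by part a. On one piece $\lambda$ is constant up to $o(1)$. For $\theta\in(0,1)$,
$$\psi(a,b)\le\frac{\theta a+(1-\theta)b}{\theta(1-\theta)}.$$
By (3.3), a piece with step numbers $(a,b)$ therefore satisfies
$$\operatorname{cost}+\theta(a-b)\ge\Big(1-\frac{J}{\lambda\theta(1-\theta)}\Big)\big(\theta a+(1-\theta)b\big)-\frac{\varepsilon M}2.$$
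The first bracket vanishes for $\theta=\rho_\pm$. For $\theta=\theta_N$ it is at least $4\alpha_N(1-\alpha_N)D^2$. In each of these cases, the terms $\theta(a-b)$ sum to $N\int_{x/N}^{x'/N}\theta+o(|\gamma|+N)$ by uniform continuity. This gives (3.4) and (3.5).

For c, use (3.2) to fix $m_0$ with $J\,\mathbb ES_\infty(0,m_0)\ge(1-\varepsilon/2)m_0$. Concatenate maximal paths between vertices at position $x_i$ spaced by $m_0$. Their weights are independent and nonnegative, and the rates they meet differ from the planar ones by $o(1)$. A Chernoff bound finishes the proof.

For d, suppose $x'>x$ and fix a small $s>0$. Use blocks of $M$ steps with $a:b$ close to $(1-\theta)^2:\theta^2$, where $\theta=\rho_--s$ at the current position. By (3.3), the cost per unit displacement is at most an arbitrarily small error plus
$$\frac{\theta^2-J/\lambda}{1-2\theta}=-\rho_-+\frac{s^2}{1-2\theta}\le-\rho_-+\frac s2.$$
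Slow bonds only lower the cost. Finish with at most $M$ steps $(1,0)$. For $x'<x$ use $\theta=\rho_++s$ in the same way. The blocks can be laid down from either end. $\square$

We write $\kappa(u)$ for the minimum of $c_0D(y)^2$ over points at distance at least $u$ from all $y_i$. By A2, $\kappa(u)>0$ for $0<u\le\delta$.

## 4 Current through One Bottleneck

In this section we isolate the bottlenecks from each other. The main result is Lemma 4.2.

The *window* of $x_i$ consists of the positions within $\delta N$ of it. Let $S_i(m,n)$ be the maximal weight from $(x_i,m)$ to $(x_i,n)$ inside the window. By A1, the arrays $S_0,\dots,S_{k-1}$ are independent and identically distributed. Write $S=S_0$. Its values on disjoint intervals are independent.

**Lemma 4.1.** *There is $\varepsilon_N\to0$ such that, overwhelmingly, all maximizing paths for $S_i$ stay within $\varepsilon_NN$ of $x_i$, and*
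$$0\le S_i(l,n)-S_i(l,m)-S_i(m,n)\le\varepsilon_NN\qquad(l\le m\le n).\tag{4.1}$$

*Proof.* By a diagonal argument it suffices to treat a fixed $\varepsilon$. Take $\varepsilon'<\min\{\varepsilon/2,\ \varepsilon\kappa(\varepsilon/2)/8\}$.

Suppose that a maximizer reaches distance $\varepsilon N$. Then it has a subpath $\gamma$ which starts and ends at the same position, at distance $\lfloor\varepsilon'N\rfloor$ from $x_i$, never comes closer, and reaches distance $\varepsilon N$. By (3.5), with error parameter $\varepsilon''$,
$$\operatorname{cost}(\gamma)\ge\tfrac12\kappa(\varepsilon'/2)|\gamma|+\tfrac14\varepsilon\kappa(\varepsilon/2)N-\varepsilon''(|\gamma|+N).$$
Replace $\gamma$ by a path which goes straight to $x_i$, follows Lemma 3.1c, and goes straight back. This costs at most $\varepsilon'N+\varepsilon''(|\gamma|+N)$. For small $\varepsilon''$ it is cheaper, a contradiction.

The first inequality in (4.1) is concatenation. For the second, delete the part of the maximizer whose levels are within $\lceil\varepsilon N\rceil$ of $2m$. Its weight is $O(\varepsilon N)$ by Lemma 3.1a. The remaining parts can both be joined to $(x_i,m)$. $\square$

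Let $v(n)^2=\operatorname{Var}S(0,n)$. We have
$$cn/N\le v(n)^2\le Cn.\tag{4.2}$$
The upper bound is the Poincaré inequality. For the lower bound, use the identity
$$\operatorname{Cov}(F,\omega_u)=\mathbb E[\omega_u\,\partial F/\partial\omega_u]\tag{4.3}$$
for exponential variables. Summing over the $O(nN)$ relevant vertices gives $\operatorname{Cov}(S(0,n),\sum\omega_u)=\mathbb ES(0,n)\ge cn$. Now apply Cauchy–Schwarz.

Define
$$\nu=\nu_N=\min\{n:Jv(n)\ge N\},\qquad T_N=\mathbb ES(0,\nu),\qquad J_N=\nu/T_N.\tag{4.4}$$
By (4.2), $cN^2\le\nu\le CN^3$. Lemma 3.1c gives $\liminf T_N/\nu\ge1/J$. By Lemma 4.1, a maximizer meets only rates within $o(1)$ of the planar ones, so (3.2) gives $\limsup T_N/\nu\le1/J$. Hence $J_N\to J$.

Here and below, complements of overwhelming events are negligible in moments, since all passage times have polynomially bounded moments.

**Lemma 4.2.** *With $m=\lfloor t\nu\rfloor$, the process $t\mapsto(m-J_NS(0,m))/N$ converges in law, locally uniformly, to a standard Brownian motion.*

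*Proof.* Let $X(m,n)=S(m,n)-\mathbb ES(m,n)$. After enlarging $\varepsilon_N$, we may assume that $|X(m,m+1)|$ and $|X(l,n)-X(l,m)-X(m,n)|$ are at most $E=\varepsilon_NN$, both overwhelmingly and in $L^4$. We may also assume that the mean of the difference in (4.1) is at most $E$.

Put $s=\varepsilon_N^{1/4}$, and let $b$ be the first integer with $v(b)\ge sN$. Then $v(b)\sim sN$, and $b\le Cs^2N^3$ by (4.2).

*Step 1. Moments of one block.* Let $\tau$ be the first $n$ with $|X(0,n)|>20sN$. Given the weights up to level $2\tau\le2b$, Chebyshev's inequality gives $|X(\tau,b)|\le8sN$ with probability at least $15/16$. In that case $|X(0,b)|\ge11sN$, outside a negligible event. Chebyshev's inequality again gives $\mathbb P(\tau\le b)\le1/2$.

Restart at $\tau$ and repeat. The probability of $j$ such stops before $b$ is at most $2^{-j}$. Each stop adds at most $21sN$ to $|X(0,\cdot)|$. Therefore
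$$\Big\|\max_{n\le b}|X(0,n)|\Big\|_4\le CsN.\tag{4.5}$$

*Step 2. Sums of blocks.* For $j\le Cs^{-2}$, the variable $X(0,jb)$ differs from a sum of $j$ independent copies of $X(0,b)$ by at most $jE=o(N)$. By (4.5), these copies satisfy Lyapunov's condition, and the largest oscillation within a block is $o(N)$ in probability.

Donsker's theorem for triangular arrays shows that $X(0,\lfloor tb/s^2\rfloor)/N$ converges to a standard Brownian motion. The same decomposition gives $v(\lfloor tb/s^2\rfloor)/N\to\sqrt t$ locally uniformly. Hence $\nu\sim b/(sJ)^2$, and $JX(0,\lfloor t\nu\rfloor)/N$ also converges to a standard Brownian motion.

*Step 3. The mean.* The function $e(n)=\mathbb ES(0,n)-n/J_N$ is additive up to $E$ and vanishes at $\nu$. If $n$ maximizes $|e|$ on $[0,\nu]$, comparison with $2n \bmod\nu$ gives $|e(n)|\le2E$. Thus $|e(n)|\le(2+t)E=o(N)$ for $n\le t\nu$. $\square$

## 5 Proofs of Theorem 2.1 and Theorem 2.2

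We now join the bottlenecks. From here on, costs are computed with $J_N$ in place of $J$. Lemma 3.1 remains valid, by its part a and $J_N\to J$.

*Proof of Theorem 2.1.* The assertions about the limit are Lemma A.1. It remains to prove convergence.

Apply Lemma 4.2 to each $S_i$, starting from the first vertex at position $x_i$ with $p\ge-4N$. By Skorokhod representation, we may assume that these $k$ processes converge almost surely to the $B_i$. By the Borel–Cantelli lemma, the events of Lemma 3.1, for each rational $\varepsilon$, and of Lemma 4.1 hold for all large $N$. Fix such a realization.

Give a vertex $u$ the time $\tau(u)=p(u)^+/\nu$. By (4.1),
$$n-m-J_NS_i(m,n)=N\big[B_i(\tau(x_i,n))-B_i(\tau(x_i,m))\big]+o(N),\tag{5.1}$$
uniformly over $i\in\mathbb Z$ and vertices with $p\ge-4N$ and bounded time. We claim that
$$\frac{n-J_NG(x,n)}N\to\mathcal H(t,z)\quad\text{whenever } x/N\to z,\ n/\nu\to t>0.\tag{5.2}$$

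*Step 1. Upper bound.* Take a chain in (2.1). By continuity of $B$, we may assume that its times increase strictly.

Start just above the initial height at position $\lfloor Ny\rfloor$, and go to $x_{i_1}$ by Lemma 3.1d. Follow a maximizer for $S_{i_1}$ until time $t_1$, go to $x_{i_2}$ by Lemma 3.1d, and continue. For the last passage, prescribe the final vertex $(x,n)$. Each passage takes time $O(N/\nu)=o(1)$, so the pieces fit together. By (3.1) and (5.1), the upper limit in (5.2) is at most the value of the chain.

*Step 2. The number of changes is bounded.* Take a maximizer in (3.1) and a small $\varepsilon>0$. Call a vertex *central* if it is within $\varepsilon N$ of some $x_i$.

We cut the path as follows. A *sojourn* starts at the first central vertex not yet used. It ends at the last central vertex before the path leaves that window or ends. The pieces before, between and after the sojourns are *transits*. Suppose that there are $l$ sojourns, and that the transits have $\Lambda$ steps in total.

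A sojourn can be extended to position $x_i$ by at most $\varepsilon N$ steps at each end. By (5.1), the $j$-th sojourn costs at least $N(\Delta_j-3\varepsilon)$, where $\Delta_j$ is the increment of the corresponding $B_i$ during it.

A nontrivial transit stays at distance at least $\varepsilon N/2$ from all $x_i$. A transit between two sojourns leaves a window. For such a transit, the first term on the right of (3.5) is at least $c_1N$, with $c_1>0$ independent of $\varepsilon$. Apply (3.5) with an error parameter much smaller than $\varepsilon$ and $\kappa(\varepsilon/2)$, and sum over all pieces:
$$p(x,n)-J_NG(x,n)\ge-3N+\tfrac14\kappa(\varepsilon/2)\Lambda+\tfrac14c_1(l-1)N+N\sum_{j=1}^l(\Delta_j-4\varepsilon).$$

The left side is at most $CN$ by Step 1. The sojourns occupy disjoint parts of a bounded time interval. By uniform continuity of $B$, only a bounded number of them have $|\Delta_j|>c_1/16$, and those increments are bounded. For $\varepsilon<c_1/64$ we conclude that
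$$l\le l_0,\qquad\Lambda\le C_\varepsilon N,$$
where $l_0$ depends on the realization but not on $\varepsilon$ or $N$.

*Step 3. Lower bound.* The transits take total time $o(1)$. Since $t>0$, there is at least one sojourn. After the gaps between their time intervals are closed, the sojourns define a chain. Apply (3.4) to each transit, with an arbitrarily small error parameter. Since $\Phi$ is Lipschitz,
$$\liminf\frac{n-J_NG(x,n)}N\ge\mathcal H(t,z)-Cl_0\varepsilon.$$
Letting $\varepsilon\to0$ proves (5.2).

*Step 4. Inversion.* Let $t_N\to t>0$ and $x/N\to z$, and put $n=\lfloor t_N\nu+aN\rfloor$. The event $h_{t_NT_N}(x)\ge n$ is the event $J_NG(x,n)\le t_N\nu$. By (5.2), it eventually holds if $a<\mathcal H(t,z)$ and eventually fails if $a>\mathcal H(t,z)$. Convergence along all such sequences is locally uniform convergence. $\square$

*Proof of Theorem 2.2.* Existence and uniqueness of $\pi$ are in Lemma A.2.

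Rescaled heights are Lipschitz, so their stationary laws are tight. Let $g$ be a subsequential limit in law. Condition on the initial configuration and apply Theorem 2.1. By stationarity, $g$ has the law of $-\int_0^{\,\cdot}\rho_{Q(t)}$ for every $t>0$. Now let $t\to\infty$ and use Lemma A.2.

For $k=2$, the variable $Q_1$ lies in $I$. In (2.2), $L_1$ can increase only at the left end of $I$, and $L_0$ only at the right end. Thus $Q_1$ is a Brownian motion of variance $2$ reflected in $I$. Its invariant law is uniform. $\square$

## 6 The Time Scale

In this section we prove Theorem 2.3. By (4.4), we need the growth of $v(n)$.

### 6.1 Slow Bonds

*Proof of Theorem 2.3a.* We derive the linear growth of the variance, known for one slow bond [BSS, BSaS], in the form needed here.

Call $(m,n)$ an *arc* if the maximizer for $S_\infty(m,n)$ avoids position $0$ between its ends. By (3.3), paths of this kind weigh at most $(4+\varepsilon)(n-m)$ with high probability. As in Lemma 3.1c, $S_\infty(m,n)\ge(1/J-\varepsilon)(n-m)$ with high probability. Since $1/J>4$, these bounds give
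$$\mathbb P\big((m,n)\text{ is an arc}\big)\le Ce^{-c\sqrt{n-m}}.$$

Every excursion of a maximizer is an arc. So we may couple $S=S_\infty$ overwhelmingly. Moreover, $S_\infty(l,n)-S_\infty(l,m)-S_\infty(m,n)$ is either zero or at most $S_\infty(m',n')$ for an arc with $m'<m<n'$. It is therefore bounded in $L^2$, uniformly in $l,m,n$.

It follows that $\mathbb ES_\infty(0,n)=n/J+O(1)$. Also, $V(n)=\operatorname{Var}S_\infty(0,n)\le Cn$ satisfies
$$|V(m+n)-V(m)-V(n)|\le C\sqrt{m+n}.$$
By the de Bruijn–Erdős form of the subadditive lemma, $V(n)/n$ has a limit $s^2$.

Let $Y$ be the weight that the maximizer collects at position $0$. Replacing the slow weights by $\omega$ gives $(1-r)Y\ge S_\infty(0,n)-\Gamma(n,n)$. Summing (4.3) over the $n$ slow vertices gives $V(n)\ge(\mathbb EY)^2/n$. Hence
$$s\ge\frac{1/J-4}{1-r}>0.$$
By (4.4), $T_N\sim N^2/\sigma^2$ with $\sigma^2=J^3s^2$, and $J_N=J+O(N^{-2})$.

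For the current we need convergence of means. Couple all initial heights with the same Poisson clocks. A ring at $x$ replaces $h(x)$ by $\min\{h(x-1),h(x+1)+1\}$. So the evolution preserves order, and commutes with minima and with adding constants.

Let $h^x$ be $h$ after an allowed jump at the bond $x$. For distinct bonds, $\min(h^x,h^y)=h$. Thus the differences $h^x_t(0)-h_t(0)$ lie in $\{0,1\}$, and at most one of them is nonzero. The martingale $u\mapsto\mathbb E[h_t(0)\mid\mathcal F_u]$ therefore has predictable quadratic variation at most $Ct$. Any two initial heights differ by at most $N$, so
$$\operatorname{Var}h_t(0)\le Ct+N^2$$
for every initial law.

In the steady state, $(h_{T_N}(0)-\nu)/N$ thus has bounded variance. By Theorems 2.1 and 2.2 and Lemma A.1, it converges in law to $B_0(1)-L_0(1)$ with $Q(0)\sim\pi$. Its mean then tends to $-\beta$, which gives the stated current.

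For $k=2$, apply Itô's formula to $(Q_1-\min I)^2$ in equilibrium. It gives $0=2-2|I|\beta$. $\square$

### 6.2 Smooth Minima

We use three known estimates for the homogeneous weights $\omega$.

**E1** ([LR, Theorem 2].) If $1/9\le a/b\le9$, then $\mathbb P(\Gamma(a,b)\ge\psi(a,b)+u(a+b)^{1/3})\le Ce^{-cu}$.

**E2** ([BGZ, Theorem 4.2]; larger widths follow by covering.) Fix $A\ge2$ and let $n$ be large. Let $U$ consist of the vertices of levels $0$ to $2n$ whose position is within $An^{2/3}$ of an affine function of the level, with slope in $[-\frac12,\frac12]$. With probability at least $1-C_Ae^{-c_Au}$, the following holds for all pairs of vertices of $U$ of levels $0$ and $2n$. The maximal weight between them and the maximal weight inside $U$ are both within $un^{1/3}$ of the corresponding value of $\psi$.

**E3** (The Tracy–Widom limit [Jo] and tightness of transversal fluctuations [BSS, BGZ].) There are $A_0,c>0$ such that, for large $n$, the following has probability at least $c$. Some path from $(0,0)$ to $(0,n)$ stays within $A_0n^{2/3}$ of position $0$ and weighs at least $4n+n^{1/3}$.

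*Proof of Theorem 2.3b.* A *slab* is the part of the window of $x_0$ between two even levels at distance $2N$. In the window,
$$(1-Cx^2/N^2)\,\omega\le w\le(1-cx^2/N^2)\,\omega.\tag{6.1}$$
Let $n=mN$ with $2\le m\le N^2$. We prove that
$$cmN^{2/3}\le v(n)^2\le C_\varepsilon mN^{2/3+2\varepsilon}.\tag{6.2}$$
By (4.1) and (4.2), $v$ varies by $o(N)$ between consecutive multiples of $N$. So (6.2) and (4.4) give the theorem.

*Step 1. Crossing a slab.* Put $R=N^{1/3+\varepsilon}$. Overwhelmingly, every path across a slab whose largest absolute position is $X$ satisfies
$$W\le4N-cX^2/N+R.\tag{6.3}$$
To see this, note that by E1 every subpath with step numbers $(a,b)$ has $\omega$-weight at most $2(a+b)-c(a-b)^2/N+R/3$. For extreme ratios, first increase the smaller number to one ninth of the larger. If the path comes within $X/2$ of position $0$, split it into three parts, the middle one having $|a-b|\ge X/2$. Otherwise apply (6.1).

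By E2 and (6.1), overwhelmingly, the best crossing between positions $\xi,\xi'\in[-\delta N/2,\delta N/2]$ satisfies
$$W\ge4N-C(\xi^2+\xi'^2)/N-R.\tag{6.4}$$

*Step 2. The upper bound in (6.2).* Divide the maximizer for $S(0,n)$ among $m$ slabs, and let $X_j$ be its largest absolute position in slab $j$. By Lemma 4.1, $X_j\le\delta N/2$.

Consider a maximal run of slabs with $cX_j^2>4RN$. The positions $\xi,\xi'$ at its ends satisfy $\xi^2,\xi'^2\le4RN/c$. Compare the maximizer with the best path that visits position $0$ at each inner boundary of the run. By (6.3) and (6.4),
$$\sum_{j\text{ in the run}}\big(cX_j^2/N-2R\big)\le C(\xi^2+\xi'^2)/N.$$
Hence $X_j^2\le CRN$ for all $j$.

Now resample one slab, and keep the points where the maximizer enters and leaves it. By (6.3) and (6.4), $S(0,n)$ overwhelmingly decreases by at most $CR$. The Efron–Stein inequality gives $v(n)^2\le CmR^2$.

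*Step 3. Typical positions.* By E2, (6.1) and superadditivity, $\mathbb ES(0,n)\ge4n-CmN^{1/3}$. The maximizer $\gamma$ has expected $\omega$-weight at most $\mathbb E\Gamma(n,n)\le4n$. Subtracting and using (6.1), we get
$$\mathbb E\sum_{(x,j)\in\gamma}\omega(x,j)\,x^2\le CnN^{4/3}.$$

The probability that some path of $2n$ steps from the origin has more than $n/100$ weights $\omega<s$ is at most $16^ns^{n/100}$. Fix $s$ so that this is at most $2^{-n}$. Then, for a large constant $A$, the expected number of vertices of $\gamma$ with $|x|>AN^{2/3}$ is at most $n/50$.

By averaging, there is $0\le d<N$ such that the expected number of these vertices on the levels $2d+2jN$, $0\le j<m$, is at most $m/50$. We use the $m-1$ slabs between these levels.

Call a crossing *narrow* if both its end positions have absolute value at most $AN^{2/3}$. By E2, there is a constant $M$ such that, with probability at least $0.9$, all narrow crossings of a slab weigh at most $4N+MN^{1/3}$. Let $p_j$ be the probability that this holds in slab $j$ and that $\gamma$ crosses slab $j$ narrowly. Then
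$$\sum_jp_j\ge0.9(m-1)-m/25\ge m/3.$$

*Step 4. The lower bound in (6.2).* Let $\mathcal A_j$ be the event that every pair of endpoints of a narrow crossing of slab $j$ is joined by a path of weight at least $4N+(M+1)N^{1/3}$. This event is increasing, and we claim that $\mathbb P(\mathcal A_j)\ge c$.

Divide the slab into three nearly equal parts. By E2 and (6.1), with probability at least $1/4$ all the endpoints can be joined to position $0$ across the two outer parts, at a loss of at most $CN^{1/3}$ relative to weight $2$ per step. Cut the middle part into $l$ equal pieces and apply E3 in each. With probability at least $c^l$ it gains at least $(c'l^{2/3}-C)N^{1/3}$. A large fixed $l$ proves the claim.

By Harris's inequality, the law of slab $j$ given $\mathcal A_j$ dominates its unconditional law. Couple the two monotonically and leave the other weights unchanged. Then $S(0,n)$ never decreases, and it increases by at least $N^{1/3}$ with probability at least $p_j$. Thus
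$$\mathbb E[S(0,n)\mid\mathcal A_j]-\mathbb ES(0,n)\ge p_jN^{1/3}.$$
Since the slabs are independent,
$$v(n)^2\ge\sum_j\operatorname{Var}\mathbb E[S(0,n)\mid\text{slab }j]\ge\sum_j\mathbb P(\mathcal A_j)\,p_j^2N^{2/3}\ge cmN^{2/3}.\qquad\square$$

## A Appendix

We prove two lemmas about (2.1). The function $\Phi$ satisfies the triangle inequality, with equality for monotone triples. Let $\theta=\lim\theta_N$. Then $g(y)+\int_0^y\theta$ is periodic, and
$$\tilde\Phi(y,z):=\Phi(y,z)+\int_y^z\theta\ \ge\ c\,\Big|\int_y^zD\Big|.$$
In particular, $\tilde\Phi(y_i,y_j)\ge c_2>0$ for $i\ne j$. Adding $\int_0^z\theta$ to (2.1) replaces $g$ by this periodic function and $\Phi$ by $\tilde\Phi$.

**Lemma A.1.** *The function $\mathcal H$ is finite and continuous, and $-\partial_z\mathcal H=\rho_Q$. The process $Q$ is Markov with values in $\mathcal P$. Moreover, $H_i=H_i(0)+B_i-L_i$, with $L_i$ as in Theorem 2.1.*

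*Proof.* We may assume that consecutive indices in a chain differ. Each change then costs at least $c_2$. By uniform continuity, only boundedly many Brownian increments of a chain exceed $c_2/2$ in absolute value. So, locally uniformly in $(t,z)$, only chains of bounded length matter. Finiteness and continuity follow, and the infimum is attained.

The triangle inequality gives $H_j\le H_i+\Phi(y_i,y_j)$. Together with $H_{i+k}=H_i-\rho$, this shows that $Q\in\mathcal P$. For $z\in[y_{i-1},y_i]$,
$$\mathcal H(t,z)=\min\Big\{H_{i-1}(t)-\int_{y_{i-1}}^z\rho_-,\ \ H_i(t)+\int_z^{y_i}\rho_+\Big\},$$
so $-\partial_z\mathcal H=\rho_Q$. Cutting chains at a time $s$ expresses $H(t)$ through $H(s)$ and later increments of $B$. This expression commutes with adding a constant to $H(s)$, so $Q$ is Markov.

By inserting stays of duration zero, we may take all changes to be between neighboring indices. Put
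$$U_i=\min\{H_{i-1}+\Phi(y_{i-1},y_i),\ H_{i+1}+\Phi(y_{i+1},y_i)\}.$$
Splitting a chain at its last change gives
$$H_i(t)=B_i(t)+\min\Big\{H_i(0),\ \min_{s\le t}\big(U_i(s)-B_i(s)\big)\Big\}.$$
This is Skorokhod's formula for reflection below $U_i$. Its regulator $L_i$ increases only when $H_i=U_i$, that is, when $Q_i=0$ or $Q_{i+1}=b_{i+1}$. $\square$

**Lemma A.2.** *The process $Q$ has a unique invariant law. It converges to this law in total variation, uniformly in the initial state.*

*Proof.* Fix a large $A$. Write $B_i(t)=-At\,\mathbf 1\{i\in k\mathbb Z\}+e_i(t)$. The event that $|e_i|\le c_2/8$ on $[0,1]$ for all $i$ has positive probability. Assume that it occurs, and use the periodic form of (2.1) on the time interval $[0,1]$.

The changes of a chain cost enough to cover its increments of $e$, up to a constant. A chain which stays at index $0$ gains $A$, up to a constant independent of the initial state in $\mathcal P$. For large $A$, an optimal chain therefore spends more than half of the time at indices in $k\mathbb Z$. In particular it visits them both before and after time $1/2$.

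Between two such visits it makes no change. Indeed, $j\ge1$ changes cost at least $jc_2$ and save at most $(j+2)c_2/4$. So every optimal chain is at an index in $k\mathbb Z$ at time $1/2$.

On this event, $H_i(1)-H_0(1/2)$, and hence $Q(1)$, does not depend on $Q(0)$. This is Doeblin's condition. $\square$

## References

[Ba] C. Bahadoran. Blockage hydrodynamics of one-dimensional driven conservative systems. *Ann. Probab.* 32 (2004).

[BB] T. Banerjee and A. Basu. Smooth or shock: universality in closed inhomogeneous driven single file motions. arXiv:1809.08949.

[BGZ] R. Basu, S. Ganguly and L. Zhang. Temporal correlation in last passage percolation with flat initial condition via Brownian comparison. *Comm. Math. Phys.* 383 (2021).

[BL] S. Bobkov and M. Ledoux. Poincaré's inequalities and Talagrand's concentration phenomenon for the exponential distribution. *Probab. Theory Related Fields* 107 (1997).

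[BSaS] R. Basu, S. Sarkar and A. Sly. Invariant measures for TASEP with a slow bond. arXiv:1704.07799.

[BSS] R. Basu, V. Sidoravicius and A. Sly. Last passage percolation with a defect line and the solution of the slow bond problem. arXiv:1408.3464.

[CD] S. Chatterjee and P. Dey. Central limit theorem for first-passage percolation time across thin cylinders. *Probab. Theory Related Fields* 156 (2013).

[DJP] P. Dey, M. Joseph and R. Peled. Longest increasing path within the critical strip. *Israel J. Math.* (2024).

[ES] D. Elboim and D. Schmid. Mixing times and cutoff for the TASEP in the high and low density phase. *Probab. Math. Phys.* 5 (2024).

[HWC] J. M. Harrison, R. J. Williams and H. Chen. Brownian models of closed queueing networks with homogeneous customer populations. *Stochastics Stochastics Rep.* 29 (1990).

[JL] S. Janowsky and J. Lebowitz. Finite-size effects and shock fluctuations in the asymmetric simple-exclusion process. *Phys. Rev. A* 45 (1992).

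[Jo] K. Johansson. Shape fluctuations and random matrices. *Comm. Math. Phys.* 209 (2000).

[KSKS] A. Kolomeisky, G. Schütz, E. Kolomeisky and J. Straley. Phase diagram of one-dimensional driven lattice gases with open boundaries. *J. Phys. A* 31 (1998).

[LR] M. Ledoux and B. Rider. Small deviations for beta ensembles. *Electron. J. Probab.* 15 (2010).

[Ma] J. Martin. Limiting shape for directed percolation models. *Ann. Probab.* 32 (2004).

[Ro] H. Rost. Non-equilibrium behaviour of a many particle process: density profile and local equilibria. *Z. Wahrsch. Verw. Gebiete* 58 (1981).

[SB] N. Sarkar and A. Basu. Nonequilibrium steady states in asymmetric exclusion processes on a ring with bottlenecks. arXiv:1403.1018.

[Se] T. Seppäläinen. Hydrodynamic profiles for the totally asymmetric exclusion process with a slow bond. *J. Stat. Phys.* 102 (2001).

[SN] J. Szavits-Nossan. Disordered exclusion process revisited: some exact results in the low-current regime. arXiv:1305.0376.
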